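\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\rd}{\operatorname{read}}
\newcommand{\uu}{\mathbf u}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Poisson boundaries of the first Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a complete description of the Poisson boundary for a family of random walks on the first Grigorchuk group. The boundary is non-trivial and is a space of configurations of germs. The step distributions have finite entropy, may be taken symmetric, and have finite moments of every order less than the growth exponent $\alpha_0\approx0.7674$ of the group. This range of moments cannot be enlarged.
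\end{abstract}

\section{Introduction}

The first Grigorchuk group $G$ is an infinite torsion group generated by four automorphisms of the rooted binary tree. It was the first known group of intermediate growth \cite{Gri}. Bartholdi \cite{Bar} proved that its ball of radius $r\ge1$ has at most $\exp(Cr^{\alpha_0})$ elements, where
\[
\alpha_0=\frac{\log 2}{\log\lambda}\approx 0.7674,\qquad \lambda^3-\lambda^2-2\lambda-4=0,\quad\lambda>0 .
\]
Erschler and Zheng \cite{EZ} showed that this exponent is exact, by an argument which goes through random walks.

The Poisson boundary of a random walk is the measure space which represents its bounded harmonic functions \cite{KV}. On a group of subexponential growth it is trivial whenever the steps have a finite first moment. Erschler \cite{Ers04} discovered that heavier tails can produce a non-trivial boundary on some non-torsion Grigorchuk groups: the germs of the walk along an orbit stabilize, as lamps do in a wreath product. The theorem of \cite{EZ} rests on a similar stabilization in $G$, for symmetric measures of finite entropy with a finite moment of any prescribed order $\beta<\alpha_0$.

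Stabilization only gives a quotient of the Poisson boundary, and identifying the whole boundary is a separate problem. For wreath products it was solved in increasing generality by Erschler \cite{Ers11}, Lyons and Peres \cite{LP}, and Frisch and Silva \cite{FS}. Brieussel, Tanaka and Zheng \cite{BTZ} solved it for the discrete affine group of a tree, whose configurations live on a Schreier graph and change along an inverted orbit. They read the position of the walk off the final configuration and conclude with a criterion of Lyons and Peres. They also note that no full description is known for the examples of \cite{Ers04}.

For groups of intermediate growth, the only complete descriptions of non-trivial boundaries that we know come from the work of Erschler and Kaimanovich \cite{EK} on groups with infinite conjugacy classes. There the boundary consists of the ends of a forest which is built together with the measure, and the construction gives no bound on moments. To our knowledge, no non-trivial boundary has been identified on a group of intermediate growth for a measure with a finite moment of positive order.

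We obtain such an identification for $G$, in the whole possible range of moments. Let $X$ be the set of infinite binary words with finitely many zeros. Each $g\in G$ has a finitely supported configuration $\Phi_g\in(\Z/2)^X$, which records its germs at the points of $X$ as in \cite{EZ}; see Section \ref{germs}.

\begin{theorem}\label{main}
There is a symmetric probability measure $\eta$ on $G$, with generating support, finite entropy and finite $\beta$-moment for every $\beta<\alpha_0$, which has the following property. Let $\mu_0$ be any probability measure on $G$ with finite first moment, let $0<p\le1$, and set
\[
\mu=p\,\eta+(1-p)\mu_0 .
\]
Then the configurations of the $\mu$-random walk converge pointwise almost surely. The space $(\Z/2)^X$, with the law of the limit, is the Poisson boundary of $(G,\mu)$, and it is non-trivial.
\end{theorem}

The measure $\eta$ is explicit, but it is built for the purpose. We do not decide whether germs give the whole boundary for the particular measures of \cite{Ers04} and \cite{EZ}. The moments in Theorem \ref{main} are optimal because of the following known consequence of Bartholdi's bound, see \cite{EZ}.

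\begin{proposition}\label{optimal}
Every probability measure on $G$ with finite $\alpha_0$-moment has trivial Poisson boundary.
\end{proposition}

Our proof follows the plan of \cite{BTZ}: configurations stabilize because inverted orbits are transient, and the final configuration is used to set small traps for the walk. The difficulty lies in the traps. In the discrete affine group one can cut the past out of the final configuration. In $G$ the long steps carry very many germs, and our estimates allow the future to alter far more than $T$ of the sites written by time $T$. This noise exceeds the entropy of the position $w_T$.

We therefore let the walk record its own position. At rare times it takes a step, called a \emph{marker}, which writes below each vertex of some level the name of that vertex. In the configuration of the walk, these names appear permuted by the position reached just before the marker. Later steps damage some names, but the damage can be detected, and the set of damaged names is independent of the past. By Shearer's inequality \cite{CGFS}, losing each name with small probability loses only a small proportion of the entropy.

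The other long steps, which ensure transience, use two ideas of \cite{EZ}. One is to iterate a substitution of Bartholdi and Erschler \cite{BE}, and the other is to move singular points by random conjugation. Rare long steps also serve to locate a walk in \cite{EK} and \cite{CFFT}. The markers and their use with Shearer's inequality appear to be new.

Section \ref{group} reviews the group, its germs and two substitutions. Section \ref{measure} constructs $\eta$. Section \ref{PB} proves Theorem \ref{main}, and Section \ref{moments} recalls the proof of Proposition \ref{optimal}.

\section{The Grigorchuk group}\label{group}

\subsection{Generalities}
Write $\T_n=\{0,1\}^n$ for the $n$-th level of the binary tree. Automorphisms act on the right, on finite and infinite words. The \emph{section} $g|_v$ is defined by $(vw).g=(v.g)(w.g|_v)$, so that
\begin{equation}\label{sections}
(gh)|_v=g|_v\,h|_{v.g}.
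\end{equation}
When $g$ fixes $\T_1$ we write $g=(g|_0,g|_1)$. The group $G$ is generated by the automorphism $a$ which changes the first letter, together with
\[
b=(a,c),\qquad c=(a,d),\qquad d=(1,b).
\]
Let $\ell$ be the word length for these generators. We use three classical facts \cite[Chapter VIII]{dlH}.
\begin{itemize}
\item The generators are involutions, $V=\{1,b,c,d\}$ is a Klein four-group, and $\langle a,d\rangle$ is dihedral of order $8$.
\item There is a homomorphism $G\to\langle a,d\rangle$ which fixes $a$ and $d$ and kills $b$.
\item For $v\in\T_1$ one has $\ell(g|_v)\le(\ell(g)+1)/2$.
\end{itemize}
The set $\mathcal N=V\cup\{a\}$ is closed under sections and inverses, and each of its elements changes at most one letter of any word. The \emph{depth} $\dep(g)$ is the least $n$ such that $g|_v\in\mathcal N$ for all $v\in\T_n$. We have $\dep(g^{-1})=\dep(g)$, and the third fact gives
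\begin{equation}\label{depth}
\dep(g)\le n+1+\log_2 L\quad\text{if $L\ge1$ and $\ell(g|_v)\le L$ for all $v\in\T_n$.}
\end{equation}

For $n\ge4$ and $i=1,2$, let $Y_i=Y_i(n)$ be the set of words in $\T_n$ having at least $i$ zeros in the positions $n-3,n-2,n-1$.

\begin{lemma}\label{Y}
Let $\dep(g)\le n-4$. Then $g|_v=1$ for all $v\in Y_1$, and $Y_2.g^{-1}\subset Y_1$. Among the elements of depth at most $n-4$, the element $g$ is determined by the vector $(v.g^{-1})_{v\in Y_2}$.
\end{lemma}

\begin{proof}
An element of $\mathcal N$ has trivial section at any word containing a zero before its last letter. This gives the first claim. The second holds because an element of $\mathcal N$ changes at most one letter. Finally, $1,a,b,c,d$ send the pair $(0000,1000)$ respectively to
\[
(0000,1000),\ (1000,0000),\ (0100,1010),\ (0100,1000),\ (0000,1010).
\]
So the vector determines the action of $g^{-1}$ on $\T_{n-4}$ and all its sections there.
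\end{proof}

\subsection{Germs and configurations}\label{germs}
The set $X$ is $G$-invariant. For $x\in X$ and large $n$, the section of $g$ at the prefix of $x$ of length $3n$ lies in $V$ and does not depend on $n$. We call it the \emph{germ} $[g]_x$. By (\ref{sections}),
\begin{equation}\label{germ}
[gh]_x=[g]_x\,[h]_{x.g}.
\end{equation}
The \emph{singular set} of $g$ is $\Sigma(g)=\{x\in X:[g]_x\ne1\}$. If $\dep(g)\le n$, it consists of the words $v1^\infty$ with $v\in\T_n$ and $g|_v\in\{b,c,d\}$. Hence $|\Sigma(g)|\le2^{\dep(g)}$, and
\begin{equation}\label{active}
\#\{v\in\T_m: g|_v\neq1\}\le2|\Sigma(g)|\qquad\text{for }m>\dep(g).
\end{equation}

Let $\Phi_g(x)$ be the class of $[g]_x$ in $V/\langle b\rangle=\Z/2$. The formula
\[
(g\cdot\Phi)(x)=\Phi_g(x)+\Phi(x.g)
\]
defines a left action of $G$ on $(\Z/2)^X$, and $\Phi_{gh}=g\cdot\Phi_h$.

\subsection{Two substitutions}
Compose the homomorphism $G\to\langle a,d\rangle$ with the automorphism which exchanges $a$ and $d$. We get a homomorphism $\theta$ with $\theta(a)=d$, $\theta(b)=1$ and $\theta(c)=\theta(d)=a$. There is also a homomorphism $\chi:G\to\Z/2$ which is $0$ on $b$ and $1$ on $a,c,d$. The automorphism $z=(a,a)a$ is an involution commuting with every $(aga,g)$. Therefore
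\[
\sigma(g)=(\theta(g),g),\qquad \zeta(g)=(aga,g)\,z^{\chi(g)}
\]
are homomorphisms. They map $G$ into itself, since they send $a,b,c,d$ to
\[
aca,\ d,\ b,\ c\qquad\text{and}\qquad a,\ badac,\ bab,\ cac
\]
respectively. These are the substitutions of Lysenok \cite{Lys} and of Bartholdi and Erschler \cite{BE}. Let $K$ be the normal closure of $\tau=abab=(ca,ac)$. It lies in the kernels of $\theta$ and $\chi$.

\begin{lemma}\label{subst}
The substitutions have the following properties.
\begin{enumerate}
\item $\ell(\sigma(g))\le3\ell(g)$ and $\ell(\zeta^i(g))\le C\lambda^i\ell(g)$.
\item If $\chi(g)=0$, then $\zeta^i(g)$ fixes $\T_i$. Its section at $v\in\T_i$ is $g$ if $v$ has an even number of zeros, and $aga$ otherwise.
\item If $k\in K$, then $\sigma(k)=(1,k)$, and $(1,k)$, $(k,1)$, $\zeta(k)$ lie in $K$.
\item If $h$ is conjugate to $b$ in $G$, then so is $\sigma^3(h)$, and
\[
\sigma(h)=(1,h),\qquad\sigma^3(h)=(a,(a,(1,h))).
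\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first bound is clear. The map $\zeta$ fixes $a$ and acts on the blocks $ab,ac,ad$ by
\[
ab\mapsto ab\,ad\,ac,\qquad ac\mapsto ab\,ab,\qquad ad\mapsto ac\,ac .
\]
The matrix of this substitution is irreducible, with characteristic polynomial $x^3-x^2-2x-4$. The Perron--Frobenius theorem gives the second bound for generators, hence for all $g$.

(2) One checks on generators that $\chi\zeta=\chi$. So $\zeta^{i+1}(g)=(a\zeta^i(g)a,\zeta^i(g))$, and the claim follows by induction.

(3) Modulo $K$ the element $b$ is central. Thus $\sigma(\tau)=[aca,d]$ is congruent to $[ada,d]=(ad)^4=1$, and $\sigma(K)\subset K$. The rest follows from $(k,1)=a(1,k)a$ and $\zeta(k)=(aka,1)(1,k)$.

(4) We have $\theta(h)=1$ and $\sigma^3(b)=b$. The elements $\sigma(h)$ and $\sigma^2(h)$ are conjugates of $d$ and $c$ by elements of $\sigma(G)$. The group $\theta\sigma(G)=\langle a,dad\rangle$ is abelian and $\theta(d)=\theta(c)=a$. Hence $\theta(\sigma(h))=\theta(\sigma^2(h))=a$.
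\end{proof}

\section{The step distribution}\label{measure}

\subsection{Scattering elements}
For finite binary words $\omega$ define conjugates $b_\omega$ of $b$ by
\[
b_\emptyset=b,\qquad b_{\epsilon\omega}=\sigma^3(a^\epsilon b_\omega a^\epsilon)\quad(\epsilon=0,1).
\]
By Lemma \ref{subst}(4), $b_\omega$ has a single singular point $x_\omega$, where $x_\emptyset=1^\infty$ and $x_{\epsilon\omega}=111(x_\omega.a^\epsilon)$. Every $x_\omega$ begins with $1$, so $\omega\mapsto x_\omega$ is injective on each $\T_r$. For $\omega\in\T_r$ we have $\ell(b_\omega)\le81^r$.

Put $k_\omega=a\sigma(b_\omega)=a(1,b_\omega)$. This element changes the first letter of every word, and
\[
\chi(k_\omega)=0,\quad ak_\omega a=k_\omega^{-1},\quad \Sigma(k_\omega)=\{0x_\omega\},\quad\Sigma(k_\omega^{-1})=\{1x_\omega\}.
\]
For $j\ge1$ let $r_j=\lceil\sqrt j\,\rceil$. The \emph{scattering element of order $j$} is the random product
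\[
s_j=k_{\omega_0}^{\epsilon_0}\ \zeta(k_{\omega_1})^{\epsilon_1}\cdots\zeta^{j-1}(k_{\omega_{j-1}})^{\epsilon_{j-1}},
\]
where all $\epsilon_i\in\{0,1\}$ and $\omega_i\in\T_{r_j}$ are independent and uniform.

\begin{lemma}\label{scatter}
Let $g$ be $s_j$ or $s_j^{-1}$.
\begin{enumerate}
\item $\Pr(x.g=x')\le2^{-j}$ for $x,x'\in X$, and $\Pr(v.g=v')\le2^{-\min(j,m)}$ for $v,v'\in\T_m$.
\item $|\Sigma(g)|\le2^j$, and $\Pr(x\in\Sigma(g))\le j2^{-r_j}$ for every $x\in X$.
\item $\ell(g)\le\lambda^{j+O(\sqrt j)}$ and $\dep(g)\le j+O(\sqrt j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{subst}(2), $\zeta^i(k_\omega)$ keeps the first $i$ letters of a word and changes the next one. Given the $\omega_i$, letter $i+1$ of $x.s_j$ is therefore $\epsilon_i$ plus a function of $\epsilon_0,\dots,\epsilon_{i-1}$. So the first $j$ letters are uniform. The bounds for $s_j^{-1}$ follow by exchanging the two points.

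(2) The element $\zeta^i(k_\omega)^{\pm1}$ has $2^i$ singular points, all of the form $vx_\omega$ with $v\in\T_{i+1}$. A given point is thus singular for at most one $\omega\in\T_{r_j}$. Both claims follow from (\ref{germ}) and the independence of the factors.

(3) The length is bounded by Lemma \ref{subst}(1). The sections of $g$ on $\T_j$ have length at most $4j\,81^{r_j}$, so (\ref{depth}) bounds the depth.
\end{proof}

\subsection{Markers}
A \emph{scale} is an integer $n=2^{2^k}$ with $k\ge1$. Given a scale, let $R=R_n$ be the least integer such that $R\ge n^{3/4}$ and $3$ divides $n+R$. We say that $v\in\T_n$ is \emph{even at $i$} if its first $i$ letters contain an even number of zeros. These $n$ parities determine $v$.

For $u\in\T_R$, let $f_u$ be the automorphism which acts as $\tau$ below $0u$ and below $1u$, and trivially elsewhere. By Lemma \ref{subst}(1) and (3), $f_u\in K$ and $\ell(f_u)\le C5^R$. It commutes with $a$. For an array $\uu=(u_{i,l})$ of words in $\T_R$, indexed by $1\le i\le n$ and $1\le l\le4n$, set
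\[
M_\uu=\prod_{i,l}\zeta^{i-1}\sigma\zeta^{n-i}(f_{u_{i,l}}).
\]
The \emph{marker of scale $n$} is $M_\uu$, with the $u_{i,l}$ independent and uniform.

\begin{lemma}\label{marker}
The element $M_\uu$ fixes $\T_{n+1+R}$. For $v\in\T_n$, $\epsilon\in\T_1$ and $u\in\T_R$, its section at $v\epsilon u$ is $\tau^{\iota(v,u)}$, where
\[
\iota(v,u)=\#\{(i,l): u_{i,l}=u\text{ and $v$ is even at }i\}.
\]
If $g$ is the marker of scale $n$ or its inverse, then $\ell(g)\le\lambda^{n+o(n)}$,
\[
|\Sigma(g)|\le16n^22^n,\qquad \Pr(x\in\Sigma(g))\le4n^22^{-R}\quad(x\in X).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{subst}, $f=\zeta^{n-i}(f_u)$ lies in $K$, fixes $\T_{n-i}$ and has all its sections there equal to $f_u$. Next $\sigma(f)=(1,f)$, whose conjugate by $a$ is $(f,1)$. So $\zeta^{i-1}\sigma(f)$ fixes $\T_n$, with section $f_u$ at the words which are even at $i$, and trivial section at the others. This proves the first claim, and shows that the order of the factors is irrelevant.

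There are $4n^2$ factors. Each has length at most $C\lambda^n5^R$, and has at most $4\cdot2^n$ singular points since $\tau$ has two. Finally, $x$ can be singular only if its letters in positions $n+2,\dots,n+R+1$ form one of the words $u_{i,l}$.
\end{proof}

\subsection{Definition of the measure}
For real $x\ge0$ put
\[
\varphi(x)=\frac{x}{\log(x+10)},\qquad \Gamma(x)=(1+x)2^{-\varphi(x)} .
\]
The function $\Gamma$ is bounded, and
\begin{equation}\label{phi}
\frac1{2\log(x+10)}\le\varphi'(x)\le\frac12 .
\end{equation}
Let $\nu_j$ and $\pi_n$ be the laws of the scattering element of order $j$ and of the marker of scale $n$. Let $\check\nu_j$ and $\check\pi_n$ be the laws of their inverses. With a normalizing constant $q_0>0$, define
\[
\eta=q_0\Big(\sum_{s\in\{a,b,c,d\}}\delta_s+\sum_{j\ge1}2^{-j+\varphi(j)}(\nu_j+\check\nu_j)
+\sum_{n\text{ scale}}2^{-n+\varphi(n)+n^{2/3}}(\pi_n+\check\pi_n)\Big).
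\]

From now on we fix $\mu=p\eta+(1-p)\mu_0$ as in Theorem \ref{main}. Constants $C$ may depend on $\mu$. We sample a step by first choosing its \emph{type} $\kappa$, with probability $q_\kappa$. A \emph{plain} type is a single element of $G$, coming from $\mu_0$ or from the first sum in $\eta$. The other types are scattering elements and markers, each with a sign indicating whether the element is inverted. We attach two numbers $N_\kappa,h_\kappa$ to each type:
\[
\begin{array}{l|ccc}
\text{type }\kappa&q_\kappa&N_\kappa&h_\kappa\\ \hline
\text{plain, }g&\le\mu_0(g)+1_{\ell(g)=1}&2^{\dep(g)}&0\\
\text{scattering, order }j&pq_02^{-j+\varphi(j)}&j2^j&j+r_j\\
\text{marker, scale }n&pq_02^{-n+\varphi(n)+n^{2/3}}&16n^22^n&n+R_n
\end{array}
\]
By Lemmas \ref{scatter} and \ref{marker}, a step $\gamma$ of type $\kappa$ satisfies
\begin{equation}\label{types}
|\Sigma(\gamma)|\le N_\kappa,\qquad\Pr(x\in\Sigma(\gamma))\le N_\kappa2^{-h_\kappa}\quad(x\in X).
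\end{equation}

\begin{lemma}\label{eta}
The measure $\eta$ is symmetric, has generating support, and has finite $\beta$-moment for all $\beta<\alpha_0$. The measures $\eta$ and $\mu$ have finite entropy, and
\[
\sum_\kappa q_\kappa N_\kappa\Gamma(h_\kappa)<\infty .
\]
\end{lemma}

\begin{proof}
Types of order or scale $j$ have weight $2^{-j+o(j)}$ and length at most $\lambda^{j+o(j)}$. So the $\beta$-moment is finite when $\lambda^\beta<2$. Each such type takes at most $\exp(Cj^3)$ values, so $\eta$ has finite entropy. So has $\mu_0$, by its first moment, and hence so has $\mu$.

In the last sum, plain types have a finite total contribution, since $2^{\dep(g)}\le2\ell(g)$ for $g\ne1$. By (\ref{phi}), there is $\epsilon>0$ such that the terms of order $j\ge2$ and of scale $n$ are at most
\[
Cj^2\,2^{-\epsilon\sqrt j/\log j}\qquad\text{and}\qquad Cn^3\,2^{n^{2/3}-\epsilon n^{3/4}/\log n}
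\]
respectively. Both are summable.
\end{proof}

\section{The Poisson boundary of the Grigorchuk group}\label{PB}

Let $\gamma_1,\gamma_2,\dots$ be independent steps of law $\mu$, and let $w_t=\gamma_1\cdots\gamma_t$. By (\ref{germ}), the germ of the walk at $x$ changes at time $t+1$ exactly when $x.w_t\in\Sigma(\gamma_{t+1})$. In other words, germs change along the inverted orbits $\Sigma(\gamma_{t+1}).w_t^{-1}$ of the singular points.

\subsection{Poisson boundary}
The Poisson boundary is the space of sample paths with the $\sigma$-field $\mathcal I$ of shift-invariant events. The group acts on it by left multiplication. See \cite{KV,Kai} for background. We use the following form of Kaimanovich's conditional entropy criterion, called the Trap criterion in \cite{BTZ}.

\begin{theorem}[Lyons--Peres {\cite[Corollary 2.3]{LP}}]\label{trap}
Consider a random walk whose step distribution has finite entropy, and a sub-$\sigma$-field $\mathcal A$ of $\mathcal I$ which is invariant under the group. Suppose that for each $\varepsilon>0$ there are $\mathcal A$-measurable random finite subsets $D_k$ of the group such that $|D_k|\le e^{\varepsilon k}$ for all large $k$ and
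\[
\limsup_{k\to\infty}\Pr(\exists\, t\ge k:\ w_t\in D_k)>0 .
\]
Then $\mathcal A=\mathcal I$ modulo null sets.
\end{theorem}

\subsection{Description of the Poisson boundary}
Let $J_t$ be the largest order of a scattering step among the first $t$ steps, with $J_t=0$ if there is none.

\begin{lemma}\label{J}
For $x,x'\in X$ and $v,v'\in\T_m$,
\[
\Pr(x.w_t=x'\mid\text{types})\le2^{-J_t},\qquad\Pr(v.w_t=v'\mid\text{types})\le2^{-J_t}+2^{-m}.
\]
Moreover, for every real $h\ge0$,
\[
\E\sum_{t\ge0}2^{-\max(h,J_t)}\le C\,\Gamma(h).
\]
\end{lemma}

\begin{proof}
For the first two bounds we may assume $J_t\ge1$. Condition on all steps except one scattering step of order $J_t$, and apply Lemma \ref{scatter}(1).

While $J_t=j$, each step increases $J_t$ with probability at least $pq_02^{-j-1+\varphi(j)}$. So the expected number of times with $J_t=j$ is at most $C2^{j-\varphi(j)}$. It remains to bound
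\[
\sum_{j\ge0}2^{j-\varphi(j)-\max(h,j)} .
\]
By (\ref{phi}), the ratio of the $j$-th term to $2^{-\varphi(h)}$ is at most $2^{-(h-j)/2}$ for $j\le h$, at most $1$ for $h<j\le2h$, and at most $2^{-j/(4\log(j+10))}$ for $j>2h$. The sum of these ratios is at most $C(1+h)$.
\end{proof}

\begin{proposition}\label{stab}
Almost surely, $[w_t]_x$ is eventually constant for every $x\in X$. In particular $\Phi_{w_t}$ converges pointwise to a configuration $\Phi_\infty$. This configuration is sparse, in the sense that
\[
\Delta(k):=\sup_{A\subset X,\ |A|=k}\ \frac1k\sum_{x\in A}\Pr(\Phi_\infty(x)\ne0)\longrightarrow0\qquad(k\to\infty).
\]
\end{proposition}

\begin{proof}
Condition on the types, and let $\kappa$ be the type of $\gamma_{t+1}$. By (\ref{types}), the event $x.w_t\in\Sigma(\gamma_{t+1})$ has conditional probability at most $N_\kappa2^{-h_\kappa}$. By Lemma \ref{J}, it also has conditional probability at most $N_\kappa2^{-J_t}$. Since $\kappa$ is independent of $J_t$, the expected number of changes at $x$ is at most
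\[
\sum_\kappa\sum_{t\ge0}q_\kappa N_\kappa\,\E\,2^{-\max(h_\kappa,J_t)}\le C\sum_\kappa q_\kappa N_\kappa\Gamma(h_\kappa)<\infty .
\]
This proves stabilization. A step of type $\kappa$ changes at most $N_\kappa$ germs, so
\[
\Delta(k)\le\sum_\kappa\sum_{t\ge0}q_\kappa N_\kappa\min\big(1/k,\ \E\,2^{-\max(h_\kappa,J_t)}\big).
\]
The right side tends to zero by dominated convergence.
\end{proof}

The limit $\Phi_\infty$ is a shift-invariant and $G$-equivariant function of the path. It therefore generates a $G$-invariant sub-$\sigma$-field $\mathcal A$ of $\mathcal I$. In view of Lemma \ref{eta} and Proposition \ref{stab}, Theorem \ref{main} reduces to the following statement.

\begin{theorem}\label{identification}
The $\sigma$-field $\mathcal A$ generated by $\Phi_\infty$ is non-trivial, and equals $\mathcal I$ modulo null sets.
\end{theorem}

\subsection{Proof of Theorems \ref{main} and \ref{identification}}
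Throughout this subsection $n$ is a large scale, $R=R_n$, and $o(1)$ refers to $n\to\infty$. Set
\[
\rho=pq_02^{-n+\varphi(n)+n^{2/3}},\qquad T=T_n=\lceil1/\rho\rceil,\qquad m=n-\sqrt n .
\]
Thus $\rho$ is the probability that a step is a marker of scale $n$ with positive sign, and $T=2^{n-o(n)}$.

We call \emph{shallow} the plain types of depth less than $m$, the scattering types of order at most $n-n^{3/5}$, and the marker types of scale less than $n$. These last scales are at most $\sqrt n$. By Lemmas \ref{scatter}(3) and \ref{marker} and by (\ref{depth}), every shallow step has depth less than $m$.

The plain types which are not shallow have total weight $O(2^{-m})$. The scattering types which are not shallow have total weight $O(2^{-n+n^{3/5}+\varphi(n)})$. Both are $o(\rho)$, as is the weight of the scales larger than $n$. Hence
\begin{equation}\label{shallow}
\Pr(\text{the first $2T$ steps are shallow})=(1-2\rho-o(\rho))^{2T}=e^{-4}+o(1).
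\end{equation}

Our first lemma says that a product of shallow steps does not reach the level at which the marker writes.

\begin{lemma}\label{depthlemma}
For $t\le2T$, the probability that the first $t$ steps are shallow and $\dep(w_t)>n-4$ is at most $2^{-m}$.
\end{lemma}

\begin{proof}
For $v\in\T_m$, let $L_v$ count the times $0\le s<2T$ at which $\gamma_{s+1}$ is shallow and has non-trivial section at $v.w_s$. Given the types, if $\gamma_{s+1}$ has shallow type $\kappa$, then by (\ref{active}) and Lemma \ref{J} the time $s$ is counted with probability at most
\[
2\min(1,N_\kappa2^{-J_s})+2N_\kappa2^{-m}.
\]
The last part of Lemma \ref{J}, with $h=\log_2N_\kappa$, gives
\[
\E L_v\le C\sum_{\kappa\text{ shallow}}q_\kappa N_\kappa\Gamma(\log_2N_\kappa)+4T2^{-m}\sum_{\kappa\text{ shallow}}q_\kappa N_\kappa .
\]
In the first sum, the plain types contribute $O(1)$, an order $j\le n$ contributes $O(j^2)$, and a scale $n'\le\sqrt n$ contributes $O(n'^3\,2^{n'^{2/3}})$. So the first sum is $O(n^32^{n^{1/3}})$. The second sum is $O(n^22^{\varphi(n)})$, which makes the second term $O(n^22^{\sqrt n-n^{2/3}})$. Therefore $\E L_v\le\Lambda/2$ for all $v$, where $\Lambda=\lceil2^{n^{2/5}}\rceil$.

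We now use Khasminskii's argument. Markov's inequality gives $\Pr(L_v\ge\Lambda)\le1/2$ for every starting vertex. The strong Markov property, at the times when the count reaches a multiple of $\Lambda$, then gives $\Pr(L_v\ge k\Lambda)\le2^{-k}$. So with probability at least $1-2^{-m}$ we have $L_v<2m\Lambda$ for all $v\in\T_m$.

If moreover the first $t$ steps are shallow, then (\ref{sections}) writes $w_t|_v$ as a product of at most $L_v$ generators. By (\ref{depth}),
\[
\dep(w_t)\le m+1+\log_2(2m\Lambda)\le n-4 .\qedhere
\]
\end{proof}

Next we explain how to read a marker. For $v\in\T_n$ and $u\in\T_R$ consider the two points
\[
y_{v,u}=v0u01^\infty,\qquad y'_{v,u}=v0u001^\infty .
\]
For a configuration $\Phi$, put
\[
U(\Phi,v)=\{u\in\T_R:\ \Phi(y_{v,u})\ne0\text{ or }\Phi(y'_{v,u})\ne0\}.
\]
We say that $v$ is \emph{legible} for $\Phi$ if $|U(\Phi,v)|\le2^R/8$. Given an array $\uu$, let $\rd_\uu(\Phi,v)$ be the word of $\T_n$ which is even at $i$ exactly when $u_{i,l}\in U(\Phi,v)$ for more than $2n$ of the $4n$ indices $l$. Legibility and reading depend on $v$ only through the set $U(\Phi,v)$.

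\begin{lemma}\label{reading}
Let $\Phi'$ have the law of $\Phi_\infty$, let $\uu$ be an independent uniform array, and put $\Psi=M_\uu\cdot\Phi'$.
\begin{enumerate}
\item Each $v\in\T_n$ is legible for $\Psi$ with probability at least $1-\delta_n$, where $\delta_n=20\Delta(2^R)+1/n\to0$.
\item With probability $1-o(1)$, every $v\in\T_n$ which is legible for $\Psi$ satisfies $\rd_\uu(\Psi,v)=v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma \ref{marker}. If $\iota(v,u)=0$, then $\Psi$ and $\Phi'$ agree at $y_{v,u}$ and $y'_{v,u}$. Hence
\begin{equation}\label{close}
|U(\Psi,v)\,\triangle\,U(\Phi',v)|\le4n^2=o(2^R).
\end{equation}
Suppose $\iota(v,u)=1$. Since $(01^\infty).\tau=001^\infty$, the marker sends $y_{v,u}$ to $y'_{v,u}$. Its section at $v0u01$ is $\tau|_{01}=d$, and this word has length $n+R+3$, a multiple of $3$. So its germ at $y_{v,u}$ is $d$, and
\[
\Psi(y_{v,u})=1+\Phi'(y'_{v,u}).
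\]
Consequently, if the words of $\uu$ are pairwise distinct and $u_{i,l}\notin U(\Phi',v)$, then
\begin{equation}\label{bit}
u_{i,l}\in U(\Psi,v)\iff v\text{ is even at }i .
\end{equation}

(1) By (\ref{close}), $v$ is legible as soon as $|U(\Phi',v)|\le2^R/10$. Since $\E|U(\Phi',v)|\le2\cdot2^R\Delta(2^R)$, Markov's inequality gives the bound. It tends to zero by Proposition \ref{stab}.

(2) The words of $\uu$ are distinct with probability at least $1-16n^42^{-R}$. By (\ref{close}), a legible $v$ satisfies $|U(\Phi',v)|\le2^R/7$. Condition on $\Phi'$, and fix an index $i$ and a word $v$ satisfying this inequality. The probability that $u_{i,l}\in U(\Phi',v)$ for at least $2n$ indices $l$ is at most $2^{4n}7^{-2n}$. The probability that this happens for some such $v$ and $i$ is at most $n(32/49)^n$. Outside these exceptional events, (\ref{bit}) shows that every parity of every legible word is read correctly.
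\end{proof}

The last ingredient is a form of Shearer's inequality \cite{CGFS}. For a vector $Z=(Z_v)_{v\in I}$ and $S\subset I$, the partial vector $Z_S$ is the function $v\mapsto Z_v$ with domain $S$.

\begin{lemma}\label{list}
Let $Z$ be a random vector with finitely many coordinates and finitely many values, and let $B>0$. One can attach to every partial vector $\mathbf z$ a list $\mathcal L(\mathbf z)$ of at most $e^B$ vectors so that the following holds. If $S\subset I$ is a random set, independent of $Z$, with $\Pr(v\notin S)\le\delta$ for all $v$, then
\[
\Pr(Z\notin\mathcal L(Z_S))\le\delta H(Z)/B .
\]
\end{lemma}

\begin{proof}
If $\mathbf z$ has domain $s$, let $\mathcal L(\mathbf z)$ consist of the vectors which have conditional probability at least $e^{-B}$ given $Z_s=\mathbf z$. The list is empty if this event is null. Order the index set. By the chain rule,
\[
H(Z\mid Z_s)\le\sum_{v\notin s}H\big(Z_v\mid(Z_{v'})_{v'<v}\big).
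\]
Averaging over $s=S$ gives $H(Z\mid Z_S)\le\delta H(Z)$. Now apply Markov's inequality to minus the logarithm of the conditional probability of $Z$ given $Z_S$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{identification}]
The law of $\Phi_\infty$ is $\mu$-stationary. If it were a point mass, its atom would be fixed by $c$. This is impossible, because $(c\cdot\Phi)(1^\infty)=1+\Phi(1^\infty)$. So $\mathcal A$ is non-trivial.

We now define the traps. For $T<t\le2T$, let
\[
Z^t=(v.w_{t-1}^{-1})_{v\in Y_2},
\]
and let $\mathcal L_t$ be the lists which Lemma \ref{list} attaches to $Z^t$ for $B=\sqrt{\delta_n}\,T$. Note that $H(Z^t)\le H(w_{t-1})\le2TH(\mu)$. For an array $\uu$ and a configuration $\Phi$, put
\[
P_\uu(\Phi)=\big\{(\rd_\uu(\Phi,v'),v'):\ v'\in Y_1\text{ is legible for }\Phi\big\}\cap(Y_2\times Y_1).
\]
If this set is the graph of a function, we regard it as a partial vector. Otherwise we declare its lists to be empty. Let $D_T$ be the set of $g\in G$ such that $\dep(g)\le n-4$ and
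\[
(v.g^{-1})_{v\in Y_2}\in\mathcal L_t\big(P_\uu(\Phi_\infty)\big)\quad\text{for some $t\in(T,2T]$ and some array }\uu .
\]
Put $D_k=\emptyset$ when $k$ is not of the form $T_n$ for a large scale $n$. These sets are $\mathcal A$-measurable. By Lemma \ref{Y},
\[
|D_T|\le T\cdot2^{4n^2R}\cdot e^{\sqrt{\delta_n}\,T}=e^{o(T)} .
\]

It remains to show that they catch the walk. Fix $t\in(T,2T]$, and condition on the event $E_t$, of probability $\rho$, that $\gamma_t$ is a marker of scale $n$ with positive sign. Write $\gamma_t=M_\uu$ and $W=w_{t-1}$, and let $\Phi'$ be the limit configuration of $\gamma_{t+1}\gamma_{t+2}\cdots$. The first $t-1$ steps, the array $\uu$ and the configuration $\Phi'$ are independent and have their usual laws. Moreover
\[
\Phi_\infty=W\cdot\Psi,\qquad\text{where }\Psi=M_\uu\cdot\Phi' .
\]
Let $S$ be the set of words in $Y_2$ which are legible for $\Psi$. This set is independent of $Z^t$. Consider the following events:
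\begin{itemize}
\item[(a)] the first $t-1$ steps are shallow and $\dep(W)\le n-4$;
\item[(b)] $\rd_\uu(\Psi,v)=v$ for every $v$ which is legible for $\Psi$;
\item[(c)] $Z^t\in\mathcal L_t(Z^t_S)$.
\end{itemize}
By (\ref{shallow}) and Lemma \ref{depthlemma}, (a) has conditional probability at least $e^{-4}-o(1)$. By Lemma \ref{reading}(2), (b) fails with probability $o(1)$. By Lemmas \ref{reading}(1) and \ref{list}, (c) fails with probability at most $2H(\mu)\sqrt{\delta_n}$. These bounds are uniform in $t$. So the event $A_t$ that $E_t$, (a), (b) and (c) all hold has probability at least $\rho(e^{-4}-o(1))$.

Suppose that $A_t$ holds, and let $v'\in Y_1$. By Lemma \ref{Y} we have $W|_{v'}=1$. Hence $\Phi_\infty(v'x)=\Psi((v'.W)x)$ for all $x\in X$, and
\[
U(\Phi_\infty,v')=U(\Psi,v'.W).
\]
Thus $v'$ is legible for $\Phi_\infty$ exactly when $v'.W$ is legible for $\Psi$. In that case $\rd_\uu(\Phi_\infty,v')=v'.W$ by (b). Since $Y_2.W^{-1}\subset Y_1$, it follows that
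\[
P_\uu(\Phi_\infty)=\{(v,v.W^{-1}):v\in S\}=Z^t_S .
\]
Together with (a) and (c), this gives $w_{t-1}\in D_T$.

The events $A_t$ are disjoint, because on $A_t$ the first step which is not shallow occurs at time $t$. Therefore
\[
\Pr(\exists\, s\ge T:\ w_s\in D_T)\ge T\rho\,(e^{-4}-o(1))\ge e^{-4}-o(1).
\]
The measure $\mu$ has finite entropy by Lemma \ref{eta}, so Theorem \ref{trap} gives $\mathcal A=\mathcal I$.
\end{proof}

\begin{remark}
By Proposition \ref{stab}, the full germs $[w_t]_x\in V$ also converge. Their limit is shift-invariant and determines $\Phi_\infty$. So it is another model of the Poisson boundary, and it is almost surely determined by its reduction modulo $\langle b\rangle$.
\end{remark}

\begin{remark}
Markers are not needed for stabilization or for non-triviality. If they are left out of $\eta$, the same estimates give a short proof of the existence result of \cite{EZ} for $G$. We do not know whether the identification survives without them, or more generally whether it holds for every measure of finite entropy and generating support whose germs stabilize.
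\end{remark}

\section{Optimality of the moments}\label{moments}

\begin{proof}[Proof of Proposition \ref{optimal}]
Consider a random walk on $G$ whose steps satisfy $\E\,\ell(\gamma_1)^{\alpha_0}<\infty$, and let $\mathcal B(r)$ be the ball of radius $r$. Bartholdi's bound gives
\[
H(\gamma_1)\le H(\ell(\gamma_1))+C\,\E\,\ell(\gamma_1)^{\alpha_0}<\infty .
\]
Since $\alpha_0<1$, the Marcinkiewicz--Zygmund law of large numbers shows that
\[
\ell(w_t)\le\sum_{s\le t}\ell(\gamma_s)=o(t^{1/\alpha_0})
\]
almost surely. For each $\varepsilon>0$, the deterministic sets $D_k=\mathcal B\big((\varepsilon k/C)^{1/\alpha_0}\big)$ therefore satisfy the hypotheses of Theorem \ref{trap} for the trivial $\sigma$-field.
\end{proof}

\end{document}
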